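\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[unicode]{hyperref}
\newcommand\A{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Cusp{\mathcal{A}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\e{\varepsilon}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\Res}{Res}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[An Effective Brauer--Siegel Theorem for $\GL_n$]{An Effective Brauer--Siegel Theorem for $\GL_n$ via Descent of Exceptional Zeros}
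\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective analogue of the Brauer--Siegel theorem for $\GL_n$ in which the ground field varies: $\log |L(1,\pi)| = o(\log C(\pi))$ as $F$ runs through Galois extensions of $\Q$ of increasing degree and $\pi$ through unitary cuspidal automorphic representations of $\GL_n(\A_F)$ with $[F:\Q] = o(\log C(\pi))$. An ineffective version holds for all fields with solvable Galois closure. Both results are unconditional, and both come from showing that an exceptional zero forces $\pi$ to be a base change.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field of degree $d$ and absolute discriminant $D_F$. The Brauer--Siegel theorem \cite{Bra} states that
\begin{equation}\label{BS}
\log \Res_{s = 1} \zeta_F(s) = o(\log D_F)
\end{equation}
as $F$ runs through Galois extensions of $\Q$ with $d = o(\log D_F)$. The difficulty lies in a possible real zero $\beta$ of $\zeta_F(s)$ close to $1$, which makes Brauer's proof ineffective. Stark \cite{Sta} showed that such a zero is inherited from a quadratic subfield, and deduced the effective bound
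\begin{equation}\label{Stark}
1 - \beta \gg \min\left\{\frac{1}{\log D_F}, D_F^{-1/d}\right\}
\end{equation}
for Galois $F \neq \Q$. Thus \eqref{BS} is effective as soon as $d \to \infty$. Stark's method was extended by V.~K.~Murty \cite{Mur} to fields with solvable Galois closure. Tsfasman and Vl\u{a}du\c{t} \cite{TV} found the form that \eqref{BS} takes when $d \asymp \log D_F$, in which case primes of small norm contribute a main term.

\begin{remark}
Recent preprints \cite{OAI,Liu} give a zero-free half-plane for finite order Hecke $L$-functions over every number field, which supersedes \eqref{Stark}. They do not apply to general cuspidal representations of $\GL_n$ with $n \geq 2$, and we make no use of them.
\end{remark}

Now let $\Cusp_n(F)$ denote the set of unitary cuspidal automorphic representations of $\GL_n(\A_F)$. For $\pi \in \Cusp_n(F)$, let $C(\pi)$ be the analytic conductor, normalised as in \eqref{conductor} so that $C(\pi) \geq (3^d D_F)^n$. The analogue of \eqref{BS} is the assertion that, for fixed $n$,
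\begin{equation}\label{BSGLn}
\log |L(1,\pi)| = o(\log C(\pi))
\end{equation}
as both $F$ and $\pi$ vary with $d = o(\log C(\pi))$.

The upper bound in \eqref{BSGLn} can be proved without the Ramanujan conjecture, as was shown by Li \cite{Li} for bounded $d$. The lower bound is again a question about real zeros. Hoffstein and Ramakrishnan \cite{HR} and Banks \cite{Ban} ruled out exceptional zeros when $\pi$ is not self-dual or $n \in \{2,3\}$. For general self-dual $\pi$ with $n \geq 4$, the argument of \cite{HR} needs unproved cases of functoriality, and the known effective estimate is Brumley's bound \cite{Bru}. In the form recorded in \cite[(1.2)]{Tho}, this reads
\begin{equation}\label{Brumley}
|L(1,\pi)| \gg_{n,F,\e} C(\pi)^{-2n - \e}.
\end{equation}

Harcos and Thorner \cite{HaTh} obtained a bound of Siegel's strength for the $\GL_1$-twists of a fixed representation. Thorner \cite[Theorem 1.1]{Tho} has since proved that for each $n$, $F$, and $\e > 0$, there is an ineffective constant $c = c(n,F,\e) > 0$ such that every $\pi \in \Cusp_n(F)$ satisfies
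\begin{equation}\label{Thorner}
|L(\sigma,\pi)| \geq c\, C(\pi)^{-\e} \quad \text{for } \sigma \geq 1 - c\, C(\pi)^{-\e}.
\end{equation}
This gives \eqref{BSGLn} when $F$ is \emph{fixed} \cite[Theorem 3.3]{Tho}. Thorner's proof forms the Rankin--Selberg convolution of $\pi$ with an auxiliary representation whose $L$-function has a zero near $1$. The two must be defined over the same field, so the proof gives no control over the dependence on $F$, which is the aspect that \eqref{BS} concerns.

We prove \eqref{BSGLn} effectively for Galois fields of growing degree.

\begin{theorem}\label{mainthm}
For each $n$, there are effectively computable constants $c, A > 0$, depending only on $n$, with the following property. Let $F/\Q$ be Galois of degree $d$, let $\pi \in \Cusp_n(F)$ be such that $L(s,\pi)$ is entire, and write $C = C(\pi)$. Then every real zero $\beta$ of $L(s,\pi)$ satisfies
\begin{equation}\label{mainzero}
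1 - \beta \geq \min\left\{\frac{c}{\log C}, C^{-A/\log 2d}\right\}.
\end{equation}
Moreover, we have the bound
\begin{equation}\label{mainvalue}
\big|\log |L(1,\pi)|\big| \leq A \left(\frac{1}{\log \log C^{1/d}} + \frac{1}{\log 2d}\right) \log C.
\end{equation}
\end{theorem}

The condition that $L(s,\pi)$ be entire is automatic for $n \geq 2$. Once the degree $d$ and the root conductor $C^{1/d}$ are large, Theorem \ref{mainthm} replaces the exponent $2n + \e$ in \eqref{Brumley} by $\e$. In contrast with \eqref{Thorner}, the constants are effective and independent of $F$. Nothing is assumed about the Galois group of $F$, and $\pi$ need not be tempered or Galois invariant.

Theorem \ref{mainthm} is a special case of a result on Rankin--Selberg $L$-functions. We call $F/K$ a \emph{cyclic tower} if $F$ is reached from $K$ by a finite, possibly empty, chain of cyclic extensions of prime degree. We write $\pi[t] = \pi \otimes |\det|^{it}$. A pair $(\pi,\pi')$ is \emph{normalised} if either $\pi' \ncong \wt{\pi}[t]$ for all $t \in \R$, in which case we put $r = 0$, or $\pi' \cong \wt{\pi}$, in which case we put $r = 1$. For such a pair, we set
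\[L^{\ast}(s,\pi \times \pi') = (s - 1)^r L(s,\pi \times \pi'), \qquad -\frac{L'}{L}(s,\pi \times \pi') = \sum_{\fa} \frac{\Lambda_{\pi \times \pi'}(\fa)}{N(\fa)^s},\]
where $\fa$ runs over the powers $\fp^k$, $k \geq 1$, of the prime ideals of $F$.

\begin{theorem}\label{RSthm}
Let $F$ have degree $d$, and let $F/K$ be a cyclic tower of degree $m$. Let $(\pi,\pi') \in \Cusp_n(F) \times \Cusp_{n'}(F)$ be a normalised pair in which $\pi'$ is the base change of an element of $\Cusp_{n'}(K)$, and write $Q = C(\pi) C(\pi')$. Then every real zero $\beta$ of $L(s,\pi \times \pi')$ satisfies
\begin{equation}\label{RSzero}
1 - \beta \geq \min\left\{\frac{c}{\log Q}, Q^{-A/m}\right\}.
\end{equation}
For $2 \leq y \leq Q$, we have that
\begin{multline}\label{RSformula}
\log |L^{\ast}(1,\pi \times \pi')| = \Re \sum_{N(\fa) \leq y} \frac{\Lambda_{\pi \times \pi'}(\fa)}{N(\fa) \log N(\fa)} - r \log \log y \\
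+ O\left(\frac{\log Q}{\log y} + \frac{\log Q}{m}\right),
\end{multline}
and consequently
\begin{equation}\label{RSvalue}
\log |L^{\ast}(1,\pi \times \pi')| \ll \left(\frac{1}{\log \log Q^{1/d}} + \frac{1}{m}\right) \log Q.
\end{equation}
The constants $c, A > 0$ and the implied constants are effectively computable and depend only on $n$ and $n'$.
\end{theorem}

When $K = \Q$ and $\pi'$ is trivial, \eqref{RSzero} is the $\GL_n$ version of \eqref{Stark}. The formula \eqref{RSformula} remains nontrivial when the root conductor is bounded, and is the counterpart of the theorem of Tsfasman and Vl\u{a}du\c{t}. In that range, which includes representations of bounded root conductor in a class field tower over a quadratic field, exceptional zeros do not occur at all.

\begin{corollary}\label{nozerocor}
For each $n$, there are effectively computable constants $c, \delta > 0$ with the following property. If $F/\Q$ is a cyclic tower of degree $d$, and $\pi \in \Cusp_n(F)$ has entire $L$-function and satisfies $C(\pi)^{1/d} \leq d^{\delta}$, then $L(\sigma,\pi) \neq 0$ for $\sigma > 1 - c/\log C(\pi)$.
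\end{corollary}

Like Stark, we move the zero to a smaller field. Stark's argument, and its automorphic version due to M.~R.~Murty and Raghuram \cite{MR}, start from an object that is already defined over the smaller field. Here $\pi$ is arbitrary, and the zero itself is used to produce such an object. The Galois conjugates of $\pi$ share its $L$-function, whereas two distinct representations cannot share an exceptional zero; this is the principle by which Hoffstein and Ramakrishnan show that an exceptional $\pi$ is self-dual. It follows that $\pi$ is Galois invariant, and so descends along a cyclic extension of prime degree by the work of Arthur and Clozel \cite{AC}. One of its descents inherits the zero, which allows the step to be repeated. On reaching $K$, the conductor has dropped from $Q$ to at most $Q^{2/m}$, and a polynomial zero-free region that is uniform in the field suffices.

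By first passing up to the Galois closure and then descending all the way to $\Q$, we also make \eqref{Thorner} uniform over a class of fields that need be neither Galois nor of large degree. This class contains all fields of degree at most $4$.

\begin{theorem}\label{secondthm}
Let $F$ be a number field of degree $d$ whose Galois closure over $\Q$ is solvable, and let $\pi \in \Cusp_n(F)$ be such that $L(s,\pi)$ is entire. For every $\e > 0$, each real zero $\beta$ of $L(s,\pi)$ satisfies
\begin{equation}\label{secondzero}
1 - \beta \gg_{n,\e} 3^{-d} C(\pi)^{-\e},
\end{equation}
and we have the bound
\begin{equation}\label{secondvalue}
\big|\log |L(1,\pi)|\big| \leq \e \log C(\pi) + O_{n,\e}(d).
\end{equation}
The implied constants are ineffective but do not depend on $F$.
\end{theorem}

Together, Theorems \ref{mainthm} and \ref{secondthm} prove \eqref{BSGLn} for every sequence of Galois fields in which each nonsolvable Galois group occurs only finitely often. This falls short of the full range of Brauer's theorem: we cannot treat fields with a fixed nonsolvable Galois group and growing discriminant. The obstruction is explained in Remark \ref{limitremark}.

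\section{Positivity}

Throughout, all cuspidal representations have degree at most a fixed integer $M$. Until Section \ref{secondsect}, all constants are effectively computable and depend only on $M$. In particular, they do not depend on the field.

Let $\pi \in \Cusp_n(F)$ have arithmetic conductor $\fq_{\pi}$. For each archimedean place $v$, the restriction to $\CC^{\times}$ of the Langlands parameter of $\pi_v$ is a sum of $n$ characters $z \mapsto (z/|z|)^{k_{v,i}} |z|^{2\nu_{v,i}}$ with $k_{v,i} \in \mathbb{Z}$. By \cite{LRS,MS}, we have $|\Re(\nu_{v,i})| \leq \frac{1}{2} - \frac{1}{n^2 + 1}$. We define
\begin{equation}\label{conductor}
C(\pi) = D_F^n N(\fq_{\pi}) \prod_{v \mid \infty} \prod_{i = 1}^{n} \left(3 + |\nu_{v,i}| + \frac{|k_{v,i}|}{2}\right)^{[F_v : \R]},
\end{equation}
and we use the same formula for isobaric sums of unitary cuspidal representations. This quantity is unchanged if $\pi$ is replaced by $\wt{\pi}$ or by its conjugate $\pi^g$ under an automorphism $g$ of $F$. Moreover,
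\begin{equation}\label{conductorfacts}
C(\pi) \geq (3^d D_F)^n, \qquad C(\pi[t]) \leq C(\pi)^2 \quad \text{for } |t| \leq 1.
\end{equation}
The trivial character $1_F$ has conductor $3^d D_F \leq C(\pi)$. Comparing central characters shows that $\pi[t] \cong \pi$ only if $t = 0$.

\begin{remark}
The conductor \eqref{conductor} differs from that of Iwaniec and Sarnak \cite{IS}, taken with the factor $D_F^n$, by a factor $e^{O(nd)}$. This comes from the estimate $|\nu| + |k|/2 \ll 1 + \big|\nu + |k|/2\big|$ for $|\Re(\nu)| \leq 1/2$, for which see Brumley's appendix to \cite{Hum}. The archimedean part of \eqref{conductor} has the advantage of transforming exactly under base change.
\end{remark}

We require the following facts about Rankin--Selberg $L$-functions \cite{JPSS,Sha,MW,GS}. For $\pi \in \Cusp_n(F)$ and $\pi' \in \Cusp_{n'}(F)$, the Euler product of $L(s,\pi \times \pi')$ converges absolutely for $\Re(s) > 1$, and
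\begin{equation}\label{trivialbound}
|\Lambda_{\pi \times \pi'}(\fp^k)| \leq n n' N(\fp)^k \log N(\fp).
\end{equation}
The completed $L$-function is
\[\xi(s,\pi \times \pi') = \left(D_F^{nn'} N(\fq_{\pi \times \pi'})\right)^{s/2} L(s,\pi \times \pi') \prod_{j = 1}^{nn'd} \Gamma_{\R}(s + \mu_j).\]
It is holomorphic for $0 < \Re(s) < 1$. It equals $\xi(1 - s,\wt{\pi} \times \wt{\pi}')$ up to a constant of modulus $1$, and $\xi(\overline{s},\wt{\pi} \times \wt{\pi}')$ is its complex conjugate. For a normalised pair, $(s(s - 1))^r \xi(s,\pi \times \pi')$ is entire of order $1$, and its zeros $\rho$, the \emph{nontrivial} zeros, satisfy $0 < \Re(\rho) < 1$.

Each shift $\mu_j$ has the form $\nu_{v,i} + \nu'_{v,i'} + |k_{v,i} + k'_{v,i'}|/2 + e_j$ with $e_j \in \{0,1\}$, where each triple $(v,i,i')$ occurs $[F_v : \R]$ times. Also $\fq_{\pi \times \pi'}$ divides $\fq_{\pi}^{n'} \fq_{\pi'}^{n}$ by \cite{BH}. With $Q = C(\pi) C(\pi')$, we therefore have that
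\begin{equation}\label{shifts}
\begin{gathered}
\Re(\mu_j) \geq -1 + \frac{2}{M^2 + 1}, \\
\log \left(D_F^{nn'} N(\fq_{\pi \times \pi'})\right) + \sum_{j} \log (3 + |\mu_j|) \ll \log Q.
\end{gathered}
\end{equation}
Finally, \cite[Lemma a]{HR} states that for any unitary cuspidal representations $\pi_1, \ldots, \pi_h$ over $F$ and every $\fa$, ramified or not,
\begin{equation}\label{positivity}
\sum_{i,j = 1}^{h} \Lambda_{\pi_i \times \wt{\pi}_j}(\fa) \geq 0.
\end{equation}

For a normalised pair and $\sigma > 1$, we put
\[P(\sigma,\pi \times \pi') = \sum_{\rho} \Re\left(\frac{1}{\sigma - \rho}\right).\]
The sum is over nontrivial zeros counted with multiplicity, and all of its terms are positive.

\begin{lemma}\label{Hadamardlemma}
Let $(\pi,\pi')$ be a normalised pair and $Q = C(\pi) C(\pi')$. For $1 < \sigma \leq 2$,
\begin{align}
P(\sigma,\pi \times \pi') & = \Re\left(\frac{L'}{L}(\sigma,\pi \times \pi')\right) + \frac{r}{\sigma - 1} + O(\log Q), \label{Hadamard} \\
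\sum_{\fa} \frac{|\Lambda_{\pi \times \pi'}(\fa)|}{N(\fa)^{\sigma}} & \leq \frac{1}{\sigma - 1} + O(\log Q), \label{absolute} \\
P(\sigma,\pi \times \pi') & \leq \frac{2}{\sigma - 1} + O(\log Q). \label{Pbound}
\end{align}
\end{lemma}

\begin{proof}
By Hadamard factorisation and the functional equation, the real part of the logarithmic derivative of $(s(s - 1))^r \xi(s,\pi \times \pi')$ at $s = \sigma$ is $P(\sigma,\pi \times \pi')$; see \cite[Theorem 5.6]{IK}. By \eqref{shifts} and Stirling's formula, the conductor and the gamma factors contribute $O(\log Q)$ to this logarithmic derivative. This proves \eqref{Hadamard}.

We apply \eqref{positivity} to $\pi[t]$ and $\wt{\pi}'$, with $t$ chosen so that $\Lambda_{\pi \times \pi'}(\fa) N(\fa)^{-it}$ is real and nonpositive. This gives
\[2 |\Lambda_{\pi \times \pi'}(\fa)| \leq \Lambda_{\pi \times \wt{\pi}}(\fa) + \Lambda_{\pi' \times \wt{\pi}'}(\fa).\]
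Since $P \geq 0$, the estimate \eqref{Hadamard} for the pairs $(\pi,\wt{\pi})$ and $(\pi',\wt{\pi}')$ now yields \eqref{absolute}. Inserting \eqref{absolute} into \eqref{Hadamard} yields \eqref{Pbound}.
\end{proof}

The next lemma is the Landau--Page argument, as in \cite{HR}. We give the proof in order to confirm that the constant does not depend on $F$.

\begin{lemma}\label{Pagelemma}
There is a constant $0 < c_1 < 1$ with the following property. Let $\pi_1, \pi_2, \pi_3$ be unitary cuspidal representations over $F$ of conductor at most $Q$, and suppose that $\pi_i \ncong \pi_j[t]$ whenever $i \neq j$ and $t \in \R$. Then $L(s,\pi_1 \times \wt{\pi}_3)$ and $L(s,\pi_2 \times \wt{\pi}_3)$ have no common real zero $\beta \geq 1 - c_1/\log Q$.
\end{lemma}

\begin{proof}
We take $c_1 < \min\{1/6, 2/(M^2 + 1)\}$. Since $\log Q > 1$, such a zero $\beta$ is nontrivial by \eqref{shifts}. The nine pairs $(\pi_i,\wt{\pi}_j)$ are normalised, with $r = 1$ exactly when $i = j$. The four with $\{i,j\} = \{1,3\}$ or $\{2,3\}$ have a zero at $\beta$. Summing \eqref{Hadamard} over the nine pairs and using \eqref{positivity}, we obtain
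\[\frac{4}{\sigma - \beta} \leq \frac{3}{\sigma - 1} + O(\log Q).\]
The choice $\sigma = 1 + 6(1 - \beta)$ gives $1/(1 - \beta) \ll \log Q$, which is false if $c_1$ is small enough.
\end{proof}

We also need a polynomial zero-free region, as in \cite{Bru}, but with no dependence on the field. The auxiliary $L$-function available for this has a zero whose order only matches that of its pole, as in \cite{Bru,Hum}, so the preceding argument gives nothing. We use instead the method of Lagarias, Montgomery, and Odlyzko \cite[Section 5]{LMO}, which Moreno \cite{Mor} adapted to Rankin--Selberg $L$-functions. It rests on the following inequality.

\begin{lemma}[{\cite[Theorem 4.2]{LMO}}]\label{powersumlemma}
Let $z_1, z_2, \ldots$ be complex numbers such that $z_1 \neq 0$, $|z_k| \leq |z_1|$ for all $k$, and $\sum_k |z_k| < \infty$. Then there is an integer $j$ with $1 \leq j \leq 24 |z_1|^{-1} \sum_k |z_k|$ for which $\Re \sum_k z_k^j \geq |z_1|^j/8$.
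\end{lemma}

\begin{lemma}\label{polylemma}
There is a constant $A_1 > 0$ such that, for every normalised pair $(\pi,\pi')$ over any number field, each real zero $\beta$ of $L(s,\pi \times \pi')$ satisfies
\[1 - \beta \geq (C(\pi) C(\pi'))^{-A_1}.\]
\end{lemma}

\begin{proof}
We may assume that $0 < \beta < 1$. Write $Q = C(\pi) C(\pi')$. If $r = 1$, let $h = 1$ and $Z(s) = L(s,\pi \times \wt{\pi})$. If $r = 0$, let $h = 2$ and
\[Z(s) = L(s,\pi \times \wt{\pi}) L(s,\pi' \times \wt{\pi}') L(s,\pi \times \pi') L(s,\wt{\pi} \times \wt{\pi}').\]
In both cases, $-Z'/Z$ has nonnegative Dirichlet coefficients by \eqref{positivity}. Moreover, $Z$ has a pole of order $h$ at $1$ and a zero of order at least $h$ at $\beta$.

At an archimedean place, the tensor product of a parameter with its dual contains the trivial representation. Hence $\Gamma_{\R}(s)$ is one of the gamma factors of $\pi \times \wt{\pi}$. It follows that $L(s,\pi \times \wt{\pi})$ is holomorphic at $s = 0$ and vanishes at $s = -2$, and likewise for $\pi'$. The function
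\[Z_0(s) = Z(s) \left(\frac{s - 1}{s - \beta}\right)^h\]
is therefore entire of order at most $1$, and $Z_0(-2) = 0$.

Let $\omega$ run over the zeros of $Z_0$ with multiplicity, and put $z_{\omega} = (2 - \omega)^{-2}$. Each $\omega$ is either a nontrivial zero $\rho$ of one of the factors of $Z$, or a pole $-\mu_j - 2k$, $k \geq 0$, of one of its $O(d)$ gamma factors. In the first case, $|z_{\omega}| \leq \Re(1/(2 - \rho))$. In the second, $|z_{\omega}| \leq (1 + 2k)^{-2}$. By \eqref{Pbound} and \eqref{conductorfacts}, we obtain
\[\sum_{\omega} |z_{\omega}| \ll \log Q + d \ll \log Q, \qquad \max_{\omega} |z_{\omega}| \geq \frac{1}{16}.\]

For $j \geq 1$, we differentiate the partial fraction expansion of $Z_0'/Z_0$ a total of $2j - 1$ times and evaluate at $s = 2$. Derivatives of $Z'/Z$ of odd order are nonnegative there, so
\[\sum_{\omega} z_{\omega}^j = h - \frac{h}{(2 - \beta)^{2j}} - \frac{1}{(2j - 1)!} \left(\frac{Z'}{Z}\right)^{(2j - 1)}(2) \leq 4j (1 - \beta).\]
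By Lemma \ref{powersumlemma}, the left-hand side is at least $16^{-j}/8$ for some $j \ll \log Q$. Thus $1 - \beta \geq 16^{-j}/(32j) \geq Q^{-A_1}$.
\end{proof}

\section{Descent}

We recall the theory of cyclic base change \cite[Chapter 3, Theorems 4.2 and 5.1]{AC}. Let $F/E$ be cyclic of prime degree $\ell$, let $g$ generate its Galois group, and let $\eta$ be a Hecke character of $E$ of order $\ell$ attached to $F/E$. Every $\tau \in \Cusp_n(E)$ has a base change $\tau_F$, which is a $g$-invariant isobaric sum of unitary cuspidal representations. Conversely, every $\pi \in \Cusp_n(F)$ with $\pi^g \cong \pi$ is of the form $\tau_F$ for some $\tau \in \Cusp_n(E)$.

At every place, the Langlands parameter of $\tau_F$ is the restriction of that of $\tau$; for the compatibility with the local Langlands correspondence, see \cite[Lemma VII.2.6]{HaTa}. In particular, $(\tau \otimes \eta)_F \cong \tau_F$, and
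\begin{equation}\label{factorisation}
L(s,\tau_F \times \tau'_F) = \prod_{i = 0}^{\ell - 1} L(s,(\tau \otimes \eta^i) \times \tau').
\end{equation}
Base change extends additively to isobaric sums, and hence by iteration to cyclic towers.

\begin{lemma}\label{conductorlemma}
Let $F/K$ be a cyclic tower of degree $m$, and let $\tau \in \Cusp_n(K)$. Then
\[D_F^{-n} C(\tau)^m \leq C(\tau_F) \leq D_F^n C(\tau)^m.\]
In particular, $C(\tau) \leq C(\tau_F)^{2/m}$.
\end{lemma}

\begin{proof}
If $w$ lies above an archimedean place $v$ of $K$, then the parameters of $\tau_F$ at $w$ and of $\tau$ at $v$ have the same restriction to $\CC^{\times}$, up to the signs of the $k_{v,i}$. Since $\sum_{w \mid v} [F_w : \R] = m [K_v : \R]$, the archimedean part of $C(\tau_F)$ is the $m$-th power of that of $C(\tau)$.

Now let $v$ be a finite place of $K$, and let $\varphi$ be the parameter of $\tau_v$, viewed as a representation of $W_{K_v} \times \SL_2(\CC)$. Let $I$ be the $m$-dimensional representation $\bigoplus_{w \mid v} \Ind_{W_{F_w}}^{W_{K_v}} 1$, and let $\fd$ be the relative discriminant of $F/K$. The formula for the conductor exponent $a(\cdot)$ of an induced representation gives
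\begin{equation}\label{induction}
a(I) = v(\fd), \qquad a(\varphi \otimes I) = v(N_{F/K}(\fq_{\tau_F})) + n v(\fd).
\end{equation}

For any parameter $V$, we have $a(V) = \int_{-1}^{\infty} \codim V^{G_u} \, du$. Here $G_u$ is the ramification group in the upper numbering for $u > 0$. For $-1 < u \leq 0$, it is the product of the inertia group with the upper triangular unipotent subgroup of $\SL_2(\CC)$. Fix $u$, and write $G = G_u$, $x = \codim \varphi^G$, and $z = \codim I^G$. As $G$ acts on $I$ through a finite quotient, $I = I^G \oplus I'$ for some $G$-stable subspace $I'$ of dimension $z$. Hence
\[(n - x)(m - z) \leq \dim (\varphi \otimes I)^G \leq (n - x)(m - z) + nz,\]
and so $|\codim (\varphi \otimes I)^G - mx| \leq nz$. Integrating over $u$, we find that
\[|a(\varphi \otimes I) - m a(\varphi)| \leq n a(I).\]

By \eqref{induction}, it follows that
\[N(\fd)^{-2n} N(\fq_{\tau})^m \leq N(\fq_{\tau_F}) \leq N(\fq_{\tau})^m.\]
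Since $D_F = D_K^m N(\fd)$, the ratio $C(\tau_F)/C(\tau)^m$ lies between $N(\fd)^{-n}$ and $N(\fd)^n$. Both claims now follow from $N(\fd)^n \leq D_F^n \leq C(\tau_F)$.
\end{proof}

\begin{proposition}\label{descentprop}
Let $F/K$ be a cyclic tower, let $\tau' \in \Cusp_{n'}(K)$ be such that $\tau'_F$ is cuspidal, and let $\pi \in \Cusp_n(F)$. Let $Q \geq \max\{C(\pi), C(\tau'_F)\}$, and suppose that $L(s,\pi \times \tau'_F)$ has a real zero $\beta \geq 1 - c_1/\log Q$. Then there exists $\tau \in \Cusp_n(K)$ such that
\[\tau_F \cong \pi \qquad \text{and} \qquad L(\beta,\tau \times \tau') = 0.\]
\end{proposition}

\begin{proof}
We use induction on $[F:K]$, the case $F = K$ being trivial. Let $F/E$ be the last step of the tower, of prime degree $\ell$, and let $g$ generate its Galois group. Write $\pi' = \tau'_F$. The automorphism $g$ permutes the prime ideals of $F$ and preserves their norms, and it fixes $\pi'$. Therefore
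\[L(s,\pi^g \times \pi') = L(s,\pi \times \pi'),\]
and both sides vanish at $\beta$.

Suppose that $\pi^g \ncong \pi$. If $\pi^g \cong \pi[t]$, then applying $g$ a total of $\ell$ times gives $\pi \cong \pi[\ell t]$, so that $t = 0$, contrary to our supposition. Moreover, neither $\pi$ nor $\pi^g$ is of the form $\wt{\pi}'[t]$, because $\wt{\pi}'[t]$ is $g$-invariant. The triple $(\pi,\pi^g,\wt{\pi}')$ then contradicts Lemma \ref{Pagelemma}.

Thus $\pi^g \cong \pi$, and $\pi$ is the base change of some $\pi_1 \in \Cusp_n(E)$. The representation $\tau'_E$ is cuspidal, since its base change to $F$ is cuspidal. By \eqref{factorisation},
\[\prod_{i = 0}^{\ell - 1} L(s,(\pi_1 \otimes \eta^i) \times \tau'_E) = L(s,\pi \times \pi').\]
Each factor on the left is holomorphic at $\beta \in (0,1)$, so one of them vanishes there. Twisting $\pi_1$ by a power of $\eta$ does not alter its base change, so we may assume that $L(\beta,\pi_1 \times \tau'_E) = 0$.

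By Lemma \ref{conductorlemma}, both $C(\pi_1)$ and $C(\tau'_E)$ are at most $Q^{2/\ell} \leq Q$. The induction hypothesis therefore applies to $E/K$ and $\pi_1$ with the same value of $Q$, and it provides the required $\tau$.
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{RSthm}}

We first show that the value at $s = 1$ is governed by the distance to the nearest zero.

\begin{lemma}\label{valuelemma}
Let $(\pi,\pi')$ be a normalised pair over a field of degree $d$, and let $Q = C(\pi) C(\pi')$. Suppose that $0 < \Delta \leq 1/\log Q$ and that $L(s,\pi \times \pi')$ has no zero in the disc $|s - 1| < \Delta$. Then for $2 \leq y \leq Q$,
\begin{multline*}
\log |L^{\ast}(1,\pi \times \pi')| = \Re \sum_{N(\fa) \leq y} \frac{\Lambda_{\pi \times \pi'}(\fa)}{N(\fa) \log N(\fa)} - r \log \log y \\
+ O\left(\frac{\log Q}{\log y} + \log \frac{1}{\Delta \log Q}\right).
\end{multline*}
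Moreover, the first two terms on the right-hand side are $O(dy)$.
\end{lemma}

\begin{proof}
We omit $\pi \times \pi'$ from the notation and put $\lambda = 1/\log Q$. Integrating \eqref{Hadamard} gives
\[\log |L^{\ast}(1 + \lambda)| - \log |L^{\ast}(1)| = \int_{1}^{1 + \lambda} P(\sigma) \, d\sigma + O(1).\]
Let $1 < \sigma \leq 1 + \Delta$, and let $\rho$ be a nontrivial zero. Then $|\sigma - \rho| \geq |1 - \rho| \geq \Delta$, so that $|1 + \Delta - \rho| \leq 2|\sigma - \rho|$. Also $\Re(\sigma - \rho) \leq \Re(1 + \Delta - \rho)$. Hence $P(\sigma) \leq 4 P(1 + \Delta) \ll 1/\Delta$ by \eqref{Pbound}. On the rest of the interval, \eqref{Pbound} gives $P(\sigma) \ll 1/(\sigma - 1)$. The integral is therefore $O(1 + \log(\lambda/\Delta))$, and so
\begin{equation}\label{shift}
\log |L^{\ast}(1)| = \Re \sum_{\fa} \frac{\Lambda(\fa)}{N(\fa)^{1 + \lambda} \log N(\fa)} - r \log \log Q + O\left(1 + \log \frac{\lambda}{\Delta}\right).
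\end{equation}

By \eqref{absolute}, $\sum_{\fa} |\Lambda(\fa)| N(\fa)^{-1 - \lambda} \ll \log Q$. The terms of \eqref{shift} with $N(\fa) > y$ thus contribute $O(\log Q/\log y)$. For $N(\fa) \leq y \leq Q$, we have $N(\fa)^{\lambda} - 1 \ll \lambda \log N(\fa)$, so replacing $N(\fa)^{1 + \lambda}$ by $N(\fa)$ in the remaining terms costs $O(1)$. Finally, $0 \leq \log \log Q - \log \log y \leq \log Q/\log y$. This proves the formula.

For the last claim, each term of the sum is $O(1)$ by \eqref{trivialbound}, and at most $d$ powers of prime ideals have any given norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RSthm}]
Let $\beta$ be a real zero with $1 - \beta \leq c_1/\log Q$, and write $\pi' = \tau'_F$. Proposition \ref{descentprop} provides $\tau \in \Cusp_n(K)$ with $\tau_F \cong \pi$ and $L(\beta,\tau \times \tau') = 0$.

The pair $(\tau,\tau')$ is normalised. Indeed, if $\tau' \cong \wt{\tau}[t]$, then $\pi' \cong \wt{\pi}[t]$, and this forces $t = 0$ because $(\pi,\pi')$ is normalised. Lemma \ref{conductorlemma} gives $C(\tau) C(\tau') \leq Q^{2/m}$. Lemma \ref{polylemma}, applied over $K$, then shows that $1 - \beta \geq Q^{-2A_1/m}$. This proves \eqref{RSzero} with $c = c_1$ and $A = 2A_1$.

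We claim that if $c_2 > 0$ is sufficiently small, then $L(s,\pi \times \pi')$ has no zero $\rho = \beta + it$ with
\[|\rho - 1| < \Delta, \qquad \text{where } \Delta = \frac{c_2 Q^{-2A/m}}{\log Q}.\]
If $r = 0$, then $\beta$ is a real zero of $L(s,\pi[t] \times \pi')$. The pair $(\pi[t],\pi')$ is normalised, and the product of its conductors is at most $Q^2$ by \eqref{conductorfacts}. So \eqref{RSzero} gives $1 - \beta \geq \Delta$, a contradiction. If $r = 1$ and $t = 0$, we apply \eqref{RSzero} directly. If $r = 1$ and $t \neq 0$, then $\rho$ and $\overline{\rho}$ are distinct nontrivial zeros. Taking $\sigma = 1 + 4\Delta$ in \eqref{Hadamard} and using \eqref{positivity}, we find that
\[\frac{10}{26\Delta} \leq 2 \Re\left(\frac{1}{\sigma - \rho}\right) \leq \frac{1}{4\Delta} + O(\log Q),\]
which is false for small $c_2$. This proves the claim.

Lemma \ref{valuelemma} now gives \eqref{RSformula}, since $\log(1/(\Delta \log Q)) \ll 1 + (\log Q)/m$. For \eqref{RSvalue}, we put $R = \log Q^{1/d}$, which exceeds $2$ by \eqref{conductorfacts}, and we take $y = 1 + \sqrt{R}$. Then
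\[dy + \frac{\log Q}{\log y} \ll \frac{\log Q}{\sqrt{R}} + \frac{\log Q}{\log R} \ll \frac{\log Q}{\log R},\]
so \eqref{RSvalue} follows from \eqref{RSformula} and the last claim of Lemma \ref{valuelemma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $H$ be a Sylow subgroup of $\mathrm{Gal}(F/\Q)$ of the largest possible order $m$, with $H$ trivial if $d = 1$. Let $K$ be its fixed field. As $H$ is solvable, $F/K$ is a cyclic tower of degree $m$. Every prime power dividing $d$ is at most $m$, so $d$ divides $\mathrm{lcm}(1,\ldots,m)$, and Chebyshev's bound gives $m \gg \log 2d$.

We apply Theorem \ref{RSthm} with $\pi' = 1_F$. The pair is normalised with $r = 0$, and $C \leq Q \leq C^2$. The bounds \eqref{RSzero} and \eqref{RSvalue} then yield \eqref{mainzero} and \eqref{mainvalue}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nozerocor}]
We apply \eqref{RSzero} with $K = \Q$ and $\pi' = 1_F$, and we take $\delta = 1/(2A)$. Then $Q^{A/d} \leq C(\pi)^{2A/d} \leq d \leq \log C(\pi)$, so every real zero satisfies $1 - \beta \gg 1/\log C(\pi)$.
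\end{proof}

\begin{remark}
The hypothesis that $\pi'$ is a base change is needed in order that $\pi$ and $\pi^g$ be paired with the same representation in Lemma \ref{Pagelemma}. For arbitrary $\pi'$, we may still take $K = F$, but then Theorem \ref{RSthm} gives only bounds that are polynomial in $Q$, uniformly over all number fields.
\end{remark}

\section{Proof of Theorem \ref{secondthm}}\label{secondsect}

\begin{lemma}\label{closurelemma}
Let $F$ have degree $d$ and solvable Galois closure, and let $\pi \in \Cusp_n(F)$. Suppose that $L(s,\pi)$ has a real zero $\beta$ with
\[1 - \beta \leq \frac{c_1}{2 \cdot 3^d \log C(\pi)}.\]
Then there exist $n_1 \leq n$ and $\tau \in \Cusp_{n_1}(\Q)$ such that $L(\beta,\tau) = 0$ and $C(\tau) \leq C(\pi)^4$.
\end{lemma}

\begin{proof}
Let $E$ be the Galois closure of $F$, and put $e = [E:\Q]$. Both $E/F$ and $E/\Q$ are cyclic towers. A solvable subgroup of the symmetric group $S_d$ has order at most $24^{(d - 1)/3}$ by a theorem of Dixon \cite{Dix}, so $e \leq 3^d$. The root discriminant of a compositum is at most the product of the root discriminants of its factors. As $E$ is the compositum of the conjugates of $F$, of which there are at most $d$, we have $D_E \leq D_F^e$. Lemma \ref{conductorlemma} now gives
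\[C(\pi_E) \leq D_F^{ne} C(\pi)^{e/d} \leq C(\pi)^{2e}.\]

We apply \eqref{factorisation}, with $\tau'$ trivial, to the cuspidal constituents at each step of the tower $E/F$. All of the factors that arise are holomorphic at $\beta$, so $L(\beta,\pi_E) = 0$. Hence $\pi_E$ has a cuspidal constituent $\pi_1 \in \Cusp_{n_1}(E)$, with $n_1 \leq n$, such that $L(\beta,\pi_1) = 0$. Moreover,
\[C(1_E) \leq C(\pi_1) \leq C(\pi_E) \leq C(\pi)^{2e}.\]

The hypothesis on $\beta$ allows us to apply Proposition \ref{descentprop} to $E/\Q$ and $\pi_1$, with $\tau' = 1_{\Q}$ and $Q = C(\pi)^{2e}$. We obtain $\tau \in \Cusp_{n_1}(\Q)$ with $\tau_E \cong \pi_1$ and $L(\beta,\tau) = 0$. Finally, $C(\tau) \leq C(\pi_1)^{2/e} \leq C(\pi)^4$ by Lemma \ref{conductorlemma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{secondthm}]
We may assume that $\e < 1$. If $\beta$ does not satisfy the hypothesis of Lemma \ref{closurelemma}, then \eqref{secondzero} is immediate. Otherwise, we apply Thorner's theorem \eqref{Thorner} to $\tau$, with $\e/4$ in place of $\e$. The ground field is now $\Q$, so the constant depends only on $n$ and $\e$, and
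\[1 - \beta \gg_{n,\e} C(\tau)^{-\e/4} \geq C(\pi)^{-\e}.\]
This proves \eqref{secondzero}.

Let $Q = C(\pi) C(1_F)$, so that $Q \leq C(\pi)^2$. We apply \eqref{secondzero} to $\pi[t]$ for $|t| \leq 1$ and use \eqref{conductorfacts}. This shows that $L(s,\pi)$ has no zero in a disc $|s - 1| < \Delta$, where $\Delta \leq 1/\log Q$ and
\[\log \frac{1}{\Delta} \leq 2\e \log C(\pi) + O_{n,\e}(d).\]
Lemma \ref{valuelemma} with $\pi' = 1_F$ and $y = \min\{Q, \exp(1/\e)\}$ then gives
\[\log |L(1,\pi)| = O_n(\e \log C(\pi)) + O_{n,\e}(d),\]
and \eqref{secondvalue} follows upon rescaling $\e$.
\end{proof}

\begin{remark}\label{limitremark}
Suppose that $F/\Q$ is Galois with group $A_5$. Proposition \ref{descentprop} moves an exceptional zero to a quintic subfield, the fixed field of a subgroup $A_4$, and so improves the exponent in Lemma \ref{polylemma} by a bounded factor only. To obtain \eqref{BSGLn} for such fields, it would suffice to descend the zero to a cuspidal representation over $\Q$ of bounded degree and conductor $C(\pi)^{O(1)}$. This is a case of nonsolvable descent, which our method does not provide.
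\end{remark}

\end{document}
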